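# Metastability and Equivalence of Ensembles for Activated Random Walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Activated Random Walks in every dimension and for every sleep rate. On the torus, we prove that the fixation time grows at an exact exponential rate, which is independent of the initial configuration and is given by a variational formula. Whenever this rate is positive, the fixation time is asymptotically exponential, the mean number of jumps obeys an Eyring–Kramers formula, and the absorbing configuration follows an explicit Gibbs law. The same variational problem governs the critical state: wherever the odometer is large, the frozen configuration of any system is close to a minimizer of one entropy functional. We do not prove that this minimizer is unique.

## 1. Model and results

### 1.1. Activated Random Walks

In Activated Random Walks (ARW), each active particle performs a simple random walk at rate 1 and, when alone, falls asleep at rate $\lambda\in(0,\infty)$. A sleeping particle is woken by any particle which joins it. On $\mathbb Z^d$, an ergodic configuration of active particles fixates if its density is below a constant $\mu_c$, and stays active if it is above [RS12, RSZ19].

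Asselah, Forien and Gaudillière [AFG24] completed the proof that $\mu_c<1$ for all $d$ and $\lambda$. Like [FG24], they show that at high density the fixation time on the torus $\mathbb T=(\mathbb Z/n\mathbb Z)^d$ is exponentially large. On the cycle this was proved for small $\lambda$ in [BGHR19], and for all supercritical densities in [HJJ24]. All these results are bounds. They do not give the rate of growth, the law of the fixation time, or the state in which the system freezes.

A second question concerns the critical state. Adding particles to a finite set $V$, with killing at the boundary, defines a Markov chain with a stationary law $\pi_V$. Levine and Silvestri [LS24] conjecture that $\pi_V$, the aggregate grown from a point source and the nearly critical system on $\mathbb Z^d$ all have the same local structure. The results we know of in this direction concern the density in dimension one [HJJ24, For25, HRS26, JJM26].

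We answer the first question and, at the level of entropy, the second.

### 1.2. Main results

Let $p=\lambda/(1+\lambda)$. We record a frozen configuration $\sigma$, with values in $\{0,1\}$, together with its *history* $\gamma=(b_x(j),t_x(j))_{x,\,j\ge1}$. Here $b_x(j)$ is the target of the $j$-th last jump from $x$, and $t_x(j)=1$ if a sleep instruction was read at $x$ just before that jump.

Under $\mathbb Q$ all these variables are independent, $b_x(j)$ being a uniform neighbour of $x$ and $t_x(j)$ being Bernoulli$(p)$. A finite history is completed by independent variables with this law. Under $\mathbb M$, the history has law $\mathbb Q$ and the $\sigma(x)$ are independent Bernoulli$(p/(1+p))$ variables.

For a finitely supported function $v$ with values in $\mathbb N=\{0,1,\dots\}$, set
$$F_v(x)=\sum_y\#\{j\le v(y):b_y(j)=x\}-v(x).$$

**Definition.** A function $v\ne0$ is *forbidden* for $(\sigma,\gamma)$ if $\sigma(x)-F_v(x)\le t_x(v(x))$ whenever $v(x)\ge1$. We write $\mathcal R_V$ for the event that no forbidden function is supported in $V$, and $\mathcal R=\mathcal R_{\mathbb Z^d}$.

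For a translation-invariant law $\nu$ of $(\sigma,\gamma)$, let $h(\nu)$ be its relative entropy per site with respect to $\mathbb M$. Define
$$h_*=\ln(1+p)-\int_{[0,1]^d}\ln\Big(1-\frac1d\sum_{i=1}^d\cos\pi k_i\Big)dk,$$
$$I(\mu)=\min\big\{h(\nu)-h_*:\ \nu(\mathcal R)=1,\ \nu(\sigma(0)=1)\ge\mu\big\}.$$

We start $N\le n^d$ active particles on $\mathbb T$, at arbitrary positions. Let $T$ be the fixation time and $J$ the total number of jumps. Let $B_n$ be a cube of side $n$.

**Theorem 1.1.** *Let $d\ge1$ and $\lambda>0$. The function $I$ is finite, continuous, convex and non-decreasing on $[0,1]$, and $\mu_*=\max\{\mu:I(\mu)=0\}$ satisfies $\mu_c\le\mu_*<1$. If $N/n^d\to\mu\in(0,1]$, then*
$$n^{-d}\ln T\longrightarrow I(\mu)\quad\text{in probability}.$$
*Moreover, $-n^{-d}\ln\pi_{B_n}(|\sigma|\ge\mu n^d)\to I(\mu)$.*

Thus $\mu_*$ is exactly the threshold above which fixation takes an exponential time. Above it we obtain sharp asymptotics. For $\sigma\in\{0,1\}^{\mathbb T}$, let
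$$\xi(\sigma)=\mathbb Q\big(\text{no forbidden function vanishes at some site of }\mathbb T\big),\qquad Z=p^N\sum_{|\sigma|=N}\xi(\sigma).$$
For a set $V$, let $D_V=\det(\mathrm{Id}-P_V)$, where $P_V$ is the transition matrix of the walk killed outside $V$. Put $D=D_{\mathbb T\setminus\{o\}}$, for any site $o$.

**Theorem 1.2.** *Let $\mu>\mu_*$. As $n\to\infty$, the following hold uniformly in $\mu n^d\le N\le n^d$ and in the initial positions.*

1. *$T/\mathbb ET$ converges in law to an exponential variable of mean 1, and $\mathbb ET$ is asymptotically independent of the initial positions.*
2. *$\mathbb EJ\sim n^dD/Z$, and $J/\mathbb EJ-T/\mathbb ET\to0$ in $L^1$.*
3. *The law of the absorbing configuration is within $e^{-cn^d}$ of $p^N\xi(\cdot)/Z$ in total variation, for some $c>0$. This configuration is asymptotically independent of $T/\mathbb ET$.*

Part 3 proves Conjectures 23 and 24 of [LS24], and the fast-mixing half of their Conjecture 25, for all densities above $\mu_*$. For small $\lambda$, a coupling argument for Conjecture 24 is given in [LS24]. In dimension one, [HJJ24, Theorem 8.4] gives $\mu_*=\mu_c$, so the whole supercritical phase is covered.

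At density one the formula has a closed form.

**Corollary 1.3.** *If $N=n^d$, then $\mathbb EJ\sim n^dD\sum_{\varnothing\ne A\subset\mathbb T}\lambda^{-|A|}/D_{\mathbb T\setminus A}$. On the cycle,*
$$\mathbb EJ\sim2n^2\,(1-e^{-2\lambda})^{-n}.$$

We turn to the critical state. Let $\mathcal G$ be the set of translation-invariant $\nu$ with $\nu(\mathcal R)=1$ and $h(\nu)=h_*$. Let $L_n$ be the empirical field of $(\sigma,\gamma)$ in $B_n$, that is, the uniform law on the translates of the periodic extension of $(\sigma,\gamma)|_{B_n}$.

**Theorem 1.4.** *The set $\mathcal G$ is non-empty, convex and compact, and it contains a law of density $\mu_c$. For each weak neighbourhood $U$ of $\mathcal G$ there are $k,c>0$ such that the following holds for large $n$.*

*Consider ARW on $\mathbb Z^d$, on a torus or on a finite set with killing, containing $B_n$. Start from any active configuration which fixates, and let $u(x)$ be the number of jumps from $x$. Then*
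$$\mathbb P\Big(L_n\notin U,\ \ u\le e^{\sqrt n}\text{ on }\partial B_n,\ \ \#\{x\in B_n:u(x)<k\}\le n^d/k\Big)\le e^{-cn^d}.$$

The two conditions on $u$ say that the cube is not too small compared with the system, and that it lies in the bulk. The theorem therefore applies in the same way to the stationary state, to aggregates with one or several sources, and to subcritical systems with a large odometer. Their spatially averaged limits are all minimizers of one functional, and they all have entropy $h_*$.

**What is not proved.** We fall short of the full universality conjecture, because we do not show that $\mathcal G$ has only one element. That statement would give the spatially averaged form of the conjecture. It would also give $\mu_*=\mu_c$, which we do not prove for $d\ge2$.

### 1.3. Heuristics

To freeze in $\sigma$, the system needs a sleep instruction at each occupied site, which costs $p^{|\sigma|}$. It must also not have frozen earlier. A forbidden function is a set of last jumps whose removal leaves a stable state, so this second condition is the absence of forbidden functions.

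On average, $1/D$ odometers are compatible with $\sigma$ for each jump from $o$. Hence the system should freeze at rate $Z/D$ per jump from $o$. Since it forgets its initial state in polynomial time, the fixation time should be exponential.

### 1.4. Sketch of the proofs

**Reading the instructions backwards.** The decomposition over settling sets in [FG24, AFG24] is an inequality. Summing over odometers as well turns it into an identity, which shows that $\pi_V$ is the law of $\sigma$ under $\mathbb M(\cdot\mid\mathcal R_V)$. Forbidden functions are modelled on Dhar's forbidden subconfigurations [Dha90]. The determinant comes from Wilson's cycle popping [Wil96]; see [BL16] for the count of recurrent states in finite abelian networks.

**Negative particles.** Superadditivity was known in dimension one [HJJ24, For25]. We obtain it in all dimensions, at the exponential scale, by separating boxes with walls which hold a negative number of particles.

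**The torus.** Seen from one site, the system is a driven chain with killing, and fixation is a rare event for this chain. We combine the regeneration of [LL24] with a clumping argument in the spirit of [Ald89]. The passage to continuous time uses a monotone coupling.

### 1.5. Organization of the paper

Section 2 describes the law of the frozen state. Section 3 studies $I$, and Section 4 proves Theorem 1.4. Section 5 proves Theorems 1.1 and 1.2. The appendix contains a technical lemma and the proof of Corollary 1.3.

## 2. General considerations

### 2.1. Stabilizing odometers

A *domain* is a finite subset of $\mathbb Z^d$ or a proper subset of a torus. By the matrix-tree theorem, $D_V$ is the probability that independent uniform arrows from the sites of $V$ contain no cycle.

We use the site-wise representation [Rol20]. Let $a_x(j)$, $j\ge1$, be the target of the $j$-th jump instruction at $x$. For $j\ge0$, let the *mark* $s_x(j)$ be 1 if the instruction following the $j$-th jump instruction is a sleep, and 0 otherwise. These variables are independent, and the marks are Bernoulli$(p)$. Set
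$$\Phi_u(x)=\sum_y\#\{j\le u(y):a_y(j)=x\}-u(x).$$

Let $\eta\in\mathbb Z^V$; negative values are allowed. An odometer $u\in\mathbb N^V$ is *stabilizing* if
$$\eta(x)+\Phi_u(x)\le s_x(u(x))\qquad\text{for all }x\in V.\tag{2.1}$$

Start from $u=0$ and repeatedly increase $u$ by one at a site where (2.1) fails. This never exceeds a stabilizing odometer $u'$. Indeed, if $u\le u'$ and $u(x)=u'(x)$, then (2.1) holds for $u$ at $x$.

On a domain, walking all particles out gives a stabilizing odometer. The procedure therefore ends at the least one, which we call $u_\eta$. Put $\sigma_\eta=\eta+\Phi_{u_\eta}$ and $|\sigma_\eta|=\sum_{x\in V}\sigma_\eta(x)$.

For $\eta\ge0$, these are the numbers of jumps and the final configuration of ARW started from active particles. If $\eta\ge1$, then $\sigma_\eta$ has law $\pi_V$ [LL24]. Instructions which such a procedure has not read remain i.i.d.

The next lemma extends a monotonicity lemma of [For25] to signed configurations.

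**Lemma 2.1.** *For every $\eta\in\mathbb Z^V$, the variable $|\sigma_\eta|$ is stochastically dominated by $|\sigma|$ under $\pi_V$.*

*Proof.* Let $\eta'=\max(\eta,1)$. Walk the particles of $\eta'-\eta$ out of $V$, and then stabilize $\eta$ with the remaining instructions. The total odometer is stabilizing for $\eta'$, so it dominates $u_{\eta'}$. Hence it sends at least as many particles out of $V$. ∎

### 2.2. Counting odometers

Call $v\ge0$ a *circulation* if $F_v\equiv0$.

**Lemma 2.2.** *Let $V$ be a domain and $r\in\mathbb Z^V$. Under $\mathbb Q$, the number of $u\in\mathbb N^V$ with $r+F_u=0$ on $V$ has mean at most $1/D_V$. If $r\ge0$, its mean is $1/D_V$, its law does not depend on $r$, and it is independent of the history down to depth $\min r$.*

*Proof.* Circulations supported in $V$ are the odometers of sequences of cycle poppings. By [Wil96], there is almost surely exactly one circulation $v$ such that the arrows $b_x(v(x)+1)$ contain no cycle. Hence $D_V\sum_v\mathbb Q(F_v\equiv0)=1$.

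Let $u^*$ be the least $u$ with $r+F_u\le0$ on $V$, constructed as above. Any solution $u$ dominates $u^*$, and the flow of $u-u^*$ in the remaining history is non-negative on $V$. Its sum over $V$ is non-positive, so $u-u^*$ is a circulation.

If $r\ge0$, then $r+F_{u^*}=0$ and $u^*\ge r$. In this case every circulation of the remaining history gives a solution. ∎

### 2.3. The law of the frozen state

Let $\gamma_\eta$ be the history of the stabilization of $\eta$. Thus $b_x(j)=a_x(u_\eta(x)-j+1)$ and $t_x(j)=s_x(u_\eta(x)-j)$ for $j\le u_\eta(x)$. Write $\tilde\pi_V=\mathbb M(\cdot\mid\mathcal R_V)$.

**Proposition 2.3.** *Let $V$ be a domain.*

*(a) We have $\mathbb M(\mathcal R_V)=D_V(1+p)^{-|V|}$, and*
$$\pi_V(\sigma)=p^{|\sigma|}\,\mathbb Q\big((\sigma,\gamma)\in\mathcal R_V\big)/D_V.$$
*As $\min\eta\to\infty$, $\mathbb P((\sigma_\eta,\gamma_\eta)\in A)\to\tilde\pi_V(A)$ for every event $A$.*

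*(b) Let $\eta,\kappa\in\mathbb N^V$, and let $A$ depend only on $\sigma$ and on the history down to depth $\kappa$. Then*
$$\mathbb P\big(u_\eta\ge\kappa,\ (\sigma_\eta,\gamma_\eta)\in A\big)\le\frac{\mathbb M(A,\ \text{no }v\le\kappa\text{ is forbidden})}{\mathbb M(\mathcal R_V)}.$$

*Proof.* Fix $u$ and $\sigma\in\{0,1\}^V$. The event $\{u_\eta=u,\ \sigma_\eta=\sigma\}$ consists of three conditions:

- $\eta+\Phi_u=\sigma$;
- $s_x(u(x))=1$ at each occupied site $x$;
- no $u-v$ with $0\ne v\le u$ is stabilizing.

Read the instructions backwards from $u$. The first condition becomes $\eta+F_u=\sigma$. The second is independent of the history and has probability $p^{|\sigma|}$. Given these two, $u-v$ automatically satisfies (2.1) where $v=0$. So the third says that no $v\le u$ is forbidden.

Summing over $u$, the law of $\gamma_\eta$ on $\{\sigma_\eta=\sigma\}$ has density $p^{|\sigma|}Y$ with respect to $\mathbb Q$. Here $Y$ counts the $u$ such that $\eta+F_u=\sigma$ and no $v\le u$ is forbidden.

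For (a), let $\eta\ge k+1$, and let $Y'$ count all solutions of $\eta+F_u=\sigma$. These all satisfy $u\ge k$, so
$$Y'\,\mathbf 1_{\mathcal R_V}\le Y\le Y'\,\mathbf 1\{\text{no }v\le k\text{ is forbidden}\}.$$
By Lemma 2.2, $Y'$ has a fixed law with mean $1/D_V$ and is independent of the history down to depth $k$. Uniform integrability gives $\mathbb Q[Y\mathbf 1_A]\to\mathbb Q(A\cap\mathcal R_V)/D_V$ for every $A$, as $k\to\infty$. Since $\sigma_\eta$ has law $\pi_V$, all three claims follow.

For (b), only the $u\ge\kappa$ are counted. Condition on the history down to depth $\kappa$ and apply Lemma 2.2 to the rest of it. ∎

## 3. The rate function

### 3.1. Existence of the limit

Write $\Psi_V(a)=-\ln\pi_V(|\sigma|\ge a)$.

**Lemma 3.1.** *Let $V$ be a domain.*

*(a) For integers $a,j\ge0$ with $a+j\le|V|$,*
$$0\le\Psi_V(a+j)-\Psi_V(a)\le j\ln(1/p)+\ln\sum_{i\le j}\binom{|V|}{i}.$$

*(b) Let $V_1,\dots,V_l\subset V$ be disjoint and pairwise non-adjacent, and let $W=V\setminus\bigcup_iV_i$. Then*
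$$\Psi_V\Big(\sum_ia_i\Big)\le\sum_i\Psi_{V_i}(a_i)+\ln\binom{|V|}{|W|}.$$

*(c) If $V'\subset V$ and $W=V\setminus V'$, then*
$$\Psi_V(a)\ge\Psi_{V'}(a-|W|)-|W|\ln(1+p)-\ln(D_{V'}/D_V).$$

*Proof.* (a) The event $\mathcal R_V$ is increasing in $\sigma$. By Proposition 2.3, filling an empty site multiplies $\pi_V(\sigma)$ by at least $p$. Fill the first $j$ empty sites, or all of them if there are fewer, and count preimages.

(b) Stabilize one particle per site in each $V_i$, independently. Let $\zeta(x)$ be the number of particles sent to $x\in W$. There are at most $\binom{|V|}{|W|}$ possible values of $\zeta$. So for some $\zeta^*$, the event that $\zeta=\zeta^*$ and each $V_i$ keeps at least $a_i$ particles has probability at least $e^{-\sum_i\Psi_{V_i}(a_i)}/\binom{|V|}{|W|}$.

Let $\eta=1$ on $\bigcup_iV_i$ and $\eta=-\zeta^*$ on $W$. On this event the odometer just built is stabilizing for $\eta$ and leaves $W$ empty. Hence $|\sigma_\eta|\ge\sum_ia_i$, and Lemma 2.1 concludes.

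(c) Use $\mathcal R_V\subset\mathcal R_{V'}$ and Proposition 2.3(a). ∎

Let $\psi_n(\mu)=n^{-d}\Psi_{B_n}(\mu n^d)$. By (a), these functions are uniformly bounded and asymptotically equicontinuous on $[0,1]$. Fill $B_n$ with cubes of side $r$, separated by walls of width one. By (a) and (b), for $\alpha\in[0,1]$,
$$\limsup_n\psi_n\big(\alpha\mu_1+(1-\alpha)\mu_2\big)\le\alpha\psi_r(\mu_1)+(1-\alpha)\psi_r(\mu_2)+o_r(1).$$
Taking $\mu_1=\mu_2$ shows that $\psi_n$ converges uniformly to a continuous non-decreasing function $\psi$. The general case shows that $\psi$ is convex.

Now let $V=\mathbb T\setminus\{o\}$ with $o$ the origin. Let $V'\simeq B_{n-1}$ be the set of sites with no zero coordinate, and $W=V\setminus V'$. The set $W\cup\{o\}$ is connected. Directing the arrows of $W$ towards $o$ along a tree therefore gives $D_V\ge(2d)^{-|W|}D_{V'}$. By Lemma 3.1,
$$n^{-d}\,\Psi_{\mathbb T\setminus\{o\}}(N-1)=\psi(N/n^d)+o(1),\quad\text{uniformly in }1\le N\le n^d.\tag{3.1}$$

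### 3.2. The variational formula

The eigenvalues of $P_{B_n}$ are $d^{-1}\sum_i\cos(\pi j_i/(n+1))$, with $1\le j_i\le n$. Hence
$$\mathbb M(\mathcal R_{B_n})=e^{-(h_*+o(1))n^d}.$$

We use the large deviation bound for product measures [FO88, Oll88]. The translation-invariant laws form a compact metrizable set, on which $h$ is affine and lower semicontinuous. For every closed set $\mathcal C$,
$$\limsup_nn^{-d}\ln\mathbb M(L_n\in\mathcal C)\le-\inf_{\mathcal C}h.$$

Let $\mathcal R^r$ be the event that no $v\le r\mathbf 1_{[-r,r]^d}$ is forbidden. It is open and closed, and it decreases to $\mathcal R$.

**Lemma 3.2.** *Let $\mathcal C$ be closed, and let $c<\inf\{h(\nu)-h_*:\nu\in\mathcal C,\ \nu(\mathcal R)=1\}$. There is $r$ such that, for large $n$,*
$$\mathbb M\big(\mathrm{dist}(L_n,\mathcal C)\le1/r,\ L_n(\mathcal R^r)\ge1-1/r\big)\le e^{-cn^d}\,\mathbb M(\mathcal R_{B_n}).$$

*Proof.* The two conditions define compact sets of laws which decrease to $\mathcal C\cap\{\nu:\nu(\mathcal R)=1\}$. By lower semicontinuity, the infimum of $h$ over these sets converges to the infimum over their intersection. ∎

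On $\mathcal R_{B_n}$ we have $L_n(\mathcal R^r)\ge1-O(r/n)$. Lemma 3.2, applied to the set of laws with density at least $\mu$, gives $\psi\ge I$.

Conversely, let $\nu(\mathcal R)=1$ and let $\rho$ be the density of $\nu$. The relative entropy of $\nu|_{B_n}$ with respect to $\tilde\pi_{B_n}$ equals $(h(\nu)-h_*+o(1))n^d$. In particular, $h(\nu)\ge h_*$. For $\theta\ge0$, the entropy inequality gives
$$\theta\rho-(h(\nu)-h_*)\le\lim_nn^{-d}\ln\pi_{B_n}\big[e^{\theta|\sigma|}\big]=\sup_\mu\big(\theta\mu-\psi(\mu)\big).$$
Since $\psi$ is convex, continuous and non-decreasing, duality yields $\psi(\rho)\le h(\nu)-h_*$. Therefore $\psi=I$.

The minimum defining $I$ is attained, by compactness. Since $I(0)=0$, the set $\mathcal G$ is non-empty. It is convex and compact, and $\mu_*$ is the largest density of its elements.

### 3.3. The threshold is non-trivial

Start from i.i.d. Poisson numbers of particles, with mean $\mu>\mu_*$, in $B_n$. By Lemma 2.1, a positive fraction of the particles leave the cube. By [RT18, Proposition 3], this implies that the system on $\mathbb Z^d$ stays active. Hence $\mu_c\le\mu_*$.

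To prove $I(1)>0$, take $\sigma\equiv1$ on $V=B_n$. A forbidden $v$ then has $F_v\ge0$ everywhere, and $F_v$ sums to zero. So the forbidden functions are the non-zero *marked* circulations, meaning those with $t_x(v(x))=1$ on their support.

Marked circulations are stable under maximum. The largest one is the only one below which the history has no forbidden function. Decomposing over its value,
$$1=\mathbb Q(\mathcal R_V)\sum_vp^{|\mathrm{supp}\,v|}\,\mathbb Q(F_v\equiv0).$$
Now $p^{|\mathrm{supp}\,v|}$ is the probability that the support avoids a random set $A$ containing each site independently with probability $1-p$. Lemma 2.2 and Proposition 2.3 then give
$$\frac1{\pi_V(\sigma\equiv1)}=\sum_{A\subset V}\lambda^{-|A|}\frac{D_V}{D_{V\setminus A}}.\tag{3.2}$$

Let $d\ge2$. The ratio $D_{V'\setminus\{x\}}/D_{V'}$ is the Green function of $V'$ at $(x,x)$, which is at most $2d$ times the graph distance from $x$ to the complement of $V'$. Let $r$ divide $n$, and keep only the sets $A$ with one point in each subcube of side $r$. Removing these points in the lexicographic order of the subcubes gives
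$$I(1)\ge r^{-d}\ln\frac{r^{d-1}}{2d(d+1)\lambda}.$$
This is positive for large $r$.

Let $d=1$. An interval of $g-1$ sites has determinant $g\,2^{1-g}$. With $\ell(z)=-\ln(1-z)$, the sum (3.2) is $n+1$ times the coefficient of $z^{n+1}$ in $\ell(z)/(1-\ell(z)/2\lambda)$. Hence $I(1)=-\ln(1-e^{-2\lambda})>0$.

By continuity, $\mu_*<1$. This also recovers the inequality $\mu_c<1$ of [AFG24].

## 4. Equivalence of ensembles: proof of Theorem 1.4

We may assume that $U$ is open. By compactness, $h-h_*$ is bounded below by a positive constant on $\{\nu\notin U:\nu(\mathcal R)=1\}$. Let $c>0$ and $r$ be given by Lemma 3.2 for $\mathcal C=U^c$.

As in [JJM26], we take a union bound over the particles entering the cube. The restriction of $u$ to $B_n$ is the least stabilizing odometer of $B_n$ for the initial configuration plus these particles. Otherwise we could lower $u$ inside $B_n$ and keep it stabilizing. When $u\le e^{\sqrt n}$ on $\partial B_n$, there are $e^{o(n^d)}$ possible inflows.

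Fix one inflow. Fix also the set $S=\{x\in B_n:u(x)<k\}$, with $|S|\le n^d/k$, and put $\kappa=k\mathbf 1_{B_n\setminus S}$. Let $A$ be the set of pairs $(\sigma,\gamma)$ which agree, in $\sigma$ and down to depth $\kappa$, with some pair satisfying $L_n\notin U$.

If $k$ is large enough, then for all large $n$:

- on $A$, we have $\mathrm{dist}(L_n,U^c)\le1/r$;
- if no $v\le\kappa$ is forbidden, then $L_n(\mathcal R^r)\ge1-(2r+1)^d/k-o(1)\ge1-1/r$.

By Proposition 2.3(b) and Lemma 3.2, each choice of the inflow and of $S$ contributes at most $e^{-cn^d}$. For large $k$ there are at most $e^{cn^d/2}$ choices of $S$. This proves the bound.

Finally, apply this bound to Poisson data of mean $\mu>\mu_c$ in $B_n$, with killing. The system on $\mathbb Z^d$ does not fixate, so for each $k$ the fraction of sites with $u<k$ tends to zero. Hence $L_n$ approaches $\mathcal G$, while its density is at most $\mu+o(1)$.

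So $\mathcal G$ contains a law of density at most $\mu_c$. It also contains one of density $\mu_*\ge\mu_c$, and it is convex. ∎

## 5. The torus: proofs of Theorems 1.1 and 1.2

Throughout this section $n$ is large, and
$$V=\mathbb T\setminus\{o\},\qquad m=n^{12d},\qquad\varepsilon=\pi_V(|\sigma|\ge N-1).$$
Note that $\varepsilon\ge p^{n^d}$. The following lemma, proved in the appendix, applies to both flows $\Phi$ and $F$.

**Lemma 5.1.** *There is a random integer $k^*$, with $\mathbb P(k^*\ge k)\le e^{-k^{1/3}}$ for $k\ge m$, such that the following holds. If $u\in\mathbb N^{\mathbb T}$ satisfies $\|\Phi_u\|_\infty\le n^d$ and $\max u>k^*$, then*
$$\max u-\min u\le Cn^{d+1}\big(n^d+(\max u)^{2/3}\big).$$
*In particular, if also $\max u\ge m$, then $\min u\ge\frac12\max u$.*

### 5.1. The system seen from one site

Let $\eta\in\mathbb Z^{\mathbb T}$ have total mass $N$. Let $u_j$ be the least odometer which equals $j$ at $o$ and satisfies (2.1) on $V$. Let $\sigma_j$ be its configuration on $V$. Set
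$$E_j=\{|\sigma_j|+s_o(j)\ge N\},\qquad K=\min\{j:E_j\text{ holds}\}.$$

The event $E_j$ says that $u_j$ also satisfies (2.1) at $o$. Any stabilizing odometer equal to $j$ at $o$ dominates $u_j$, and so forces $E_j$. Hence $u_\eta=u_K$. By Lemma 2.1, for every such $\eta$,
$$\mathbb P(E_j)\le\varepsilon.\tag{5.1}$$

If $\eta\ge0$ on $V$, then $(\sigma_j)$ is the chain on $V$ driven at the neighbours of $o$. If $\eta\ge1$ on $V$, it is stationary, and then $\mathbb P(E_j)\ge p\varepsilon$.

Let $\mathcal F_k$ be generated by $s_o(0),\dots,s_o(k)$ and by the instructions read in computing $u_0,\dots,u_k$. A mark in $V$ is read only when its site holds exactly one particle.

**Lemma 5.2.** *Let $\eta\ge0$. Given $\mathcal F_k$, the law of $(\sigma_j,s_o(j))_{j\ge k+m}$ is within $\delta=e^{-n^{2d}}$ of the stationary one in total variation.*

*Proof.* This is a version of the strong stationary time of [LL24]. Launch the next $m$ particles from $o$ one at a time. Each walks until it reaches $o$ or an empty site. These moves are legal and read no mark.

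Call a site *fresh* if it is occupied and its current mark is unread. Fresh sites stay fresh, and every site of $V$ reached by one of these particles becomes fresh.

A walk from $o$ hits a given site before returning with probability at least $1/(d^2n)$. So each particle has at least this probability of creating a new fresh site, as long as some site is not fresh. With probability at least $1-\delta$, all sites are fresh after $m$ launches. The configuration is then $\mathbf 1_V$ with unread instructions, and its stabilization has law $\pi_V$. ∎

Since $\delta=o(\varepsilon^2)$, (5.1) and Lemma 5.2 give
$$\mathbb P(K\le k)\le(k+1)\varepsilon,\qquad\mathbb P(K>jm)\le(1-p\varepsilon/2)^j.\tag{5.2}$$
By Lemma 5.1, there is a constant $C'$ such that
$$|J-n^dK|\le n^dk^*+n^{C'}(1+K^{2/3}).\tag{5.3}$$

### 5.2. Proof of Theorem 1.1

By (3.1), (5.2) and (5.3), $n^{-d}\ln(1+J)\to I(\mu)$ in probability.

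Until time $T$, jumps occur at a total rate between 1 and $N$. So with high probability $T\le2J+n$ and $J\le2NT+n$. With high probability we also have $T\ge n^{-2d}$. Hence $n^{-d}\ln T\to I(\mu)$. The other claims were proved in Section 3. ∎

### 5.3. The exponential law

From now on $N\ge\mu n^d$ with $\mu>\mu_*$. By (3.1), $\varepsilon\le e^{-cn^d}$.

For a set $A$ of configurations on $\mathbb T$, let $C_k(A)$ be the event that:

- $E_k$ holds;
- none of $E_{k-m},\dots,E_{k-1}$ holds;
- the configuration of $u_k$ lies in $A$.

Let $\beta(A)$ be the stationary probability of $C_m(A)$, and let $\beta\le\varepsilon$ be the total mass of this measure.

Write $G(k)=\mathbb P(K\ge k)$. By (5.1) and Lemma 5.2, $\mathbb P(K=j)\le2\varepsilon G(j-m)$ for all $j$. Summing over $k-m\le j<k$ and using induction on $k$, we get
$$G(k)\ge(1-4m\varepsilon)\,G(k-m).$$

Let $k\ge2m$. The event $\{K=k,\ \sigma_\eta\in A\}$ equals $C_k(A)\cap\{K\ge k-m\}$. Lemma 5.2 gives
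$$\mathbb P\big(C_k(A),\ K\ge k-2m\big)=G(k-2m)\big(\beta(A)+O(\delta)\big),$$
$$\mathbb P\big(E_k,\ k-2m\le K<k-m\big)\le4m\varepsilon^2\,G(k-3m).$$
Therefore, uniformly in $k\ge2m$ and in $A$,
$$\mathbb P\big(K=k,\ \sigma_\eta\in A\mid K\ge k\big)=\beta(A)+O(m\varepsilon^2).\tag{5.4}$$

Comparing with the second bound in (5.2) shows that $\beta\ge c'\varepsilon/m$. The error in (5.4) is thus exponentially small relative to $\beta$. Also $\mathbb P(K<2m)\le2m\varepsilon$.

It follows that $\beta K$ converges to an exponential variable, together with its mean. Given $K=k\ge2m$, the law of $\sigma_\eta$ is exponentially close to $\beta(\cdot)/\beta$. By (5.3),
$$\mathbb E|J-n^dK|=o(n^d/\beta).$$

### 5.4. Computation of the prefactor

Let $\xi_m(\sigma)=\mathbb Q(\text{no forbidden }v\text{ has }v(o)\le m)$. To compute $\beta$, take $\eta=M\ge1$ on $V$, and choose $\eta(o)$ so that the total mass is $N$.

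On the event $C_m$, the site $o$ holds 0 or 1 particle, because $|\sigma_m|\le|\sigma_{m-1}|+1\le N$. The event $C_m(\{\sigma\})$ says that $u_m$ has configuration $\sigma$, that $\sigma(o)\le s_o(m)$, and that no $v\le u_m$ is forbidden.

Let $M\to\infty$, so that $u_m\to\infty$ on $V$. Apply Proposition 2.3(a) conditionally on the instructions at $o$. We obtain
$$\beta(\sigma)=p^N\xi_m(\sigma)/D.$$

It remains to replace $\xi_m$ by $\xi$. The two events differ in two ways.

*First case: some forbidden $v$ vanishes somewhere and has $v(o)>m$.* A forbidden function satisfies $F_v\ge-1$ and $\sum F_v=0$, so $\|F_v\|_\infty\le n^d$. By Lemma 5.1, this case has probability at most $e^{-n^{4d}}$. Since $D\ge(2d)^{-n^d}$, its total weight is at most $(4d)^{n^d}e^{-n^{4d}}\le\delta$.

*Second case: no forbidden function vanishes anywhere, but some forbidden $v\ge1$ has $v(o)\le m$.* By the same limit, the total weight of this case is at most the upper limit, as $M\to\infty$, of
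$$\mathbb P\big(E_m,\ u_m\ge u_\eta+1\text{ at every site}\big).$$
On this event $K<m$, which has probability at most $m\varepsilon$.

Moreover, $u_m-u_\eta$ is stabilizing for $\sigma_\eta$ with the instructions left after $u_\eta$. Being positive everywhere, it does not use the marks of index 0, which we may resample. We get a new system, with independent instructions, which fixates within $m$ jumps from $o$. By (5.1), this has conditional probability at most $(m+1)\varepsilon$.

Altogether,
$$\sum_{|\sigma|=N}\big|\beta(\sigma)-p^N\xi(\sigma)/D\big|\le(m+1)^2\varepsilon^2+\delta.\tag{5.5}$$
This is exponentially small relative to $\beta$. Hence $\beta\sim Z/D$, which proves the statements of Theorem 1.2 about $J$ and about the law of the absorbing configuration.

### 5.5. Continuous time

We show that $T$ is asymptotically proportional to $J$. Here we use the full stacks, including the sleep instructions. Each site executes its next instruction at rate $1+\lambda$ times its number of active particles.

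Let $J(t)$ be the number of jumps up to time $t$. Put $t_0=8n^dm$ and $\ell=n^{d+1}t_0$. For a configuration $\zeta$ of $N$ active or sleeping particles, let $f(\zeta)=\mathbb E_\zeta J(\ell)$. Let $f^*=f(\zeta^*)$ be the maximum of $f$.

**Lemma 5.3.** *For every $\zeta$, we have $f^*-f(\zeta)\le Nt_0+2+2N\ell\,\mathbb P_\zeta(T\le t_0)$.*

*Proof.* Match the particles of $\zeta$ with those of $\zeta^*$. Force each one to walk until it reaches its target, ignoring sleep instructions. Let $g$ count the instructions used. The instructions beyond $g$ are i.i.d. Except with exponentially small probability, $g$ contains at most $m$ jumps.

Run the process from $\zeta$ with the same stacks. Suppose that it is still active at time $t_0$. Except with exponentially small probability, it has then made at least $t_0/2$ jumps. By Lemma 5.1, it has made more than $m$ jumps at every site, and so has passed $g$ everywhere.

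At time $t_0$, start a second process from $\zeta^*$, reading the stacks beyond $g$. We can couple the clocks so that it never overtakes the first one. Indeed, at a site where both have reached the same instruction, the first process has at least as many particles. If both have exactly one, it sleeps in both or in neither, according to the last instruction read.

So $J(t_0+\ell)$ is at least the number of jumps of the second process in time $\ell$. This holds outside an event of probability at most $\mathbb P_\zeta(T\le t_0)+e^{-n}$. The latter number is dominated by a Poisson variable of mean $N\ell$, and $\mathbb E_\zeta J(t_0+\ell)\le f(\zeta)+Nt_0$. The lemma follows. ∎

Cut time into blocks of length $\ell$, and let $R=\lceil T/\ell\rceil$. Subtract from the number of jumps in each block its conditional mean. This gives a martingale whose increments have second moment at most $(2N\ell)^2$.

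At most one block starts less than $t_0$ before $T$. Summing Lemma 5.3 over the blocks therefore gives
$$\mathbb E|J-f^*R|\le2N\ell\sqrt{\mathbb ER}+(Nt_0+2)\,\mathbb ER+2N\ell.$$

Since $\mathbb ET\le\mathbb EJ\le N\,\mathbb ET$, the mean $\mathbb ER$ is exponentially large. Since $\mathbb EJ\le f^*\,\mathbb ER$, we have $f^*\ge\ell/2$. Hence
$$\mathbb E\big|J-(f^*/\ell)\,T\big|=o(\mathbb EJ).$$
The constant $f^*/\ell$ does not depend on the initial positions. This completes the proof of Theorem 1.2. ∎

## Appendix: remaining proofs

### A.1. Proof of Lemma 5.1

Let $k^*$ be the largest $k$ for which
$$\big|\#\{j\le i:a_y(j)=x\}-i/2d\big|>k^{2/3}$$
for some $i\le k$ and some neighbours $x,y$, with $k^*=0$ if there is none. By the maximal form of Hoeffding's inequality, a given $k$ has this property with probability at most $4dn^de^{-2k^{1/3}}$. Summing gives the tail bound.

Let $k=\max u>k^*$, and let $P$ be the transition matrix of the walk on $\mathbb T$. Then
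$$|Pu-u|\le\|\Phi_u\|_\infty+2dk^{2/3}.$$
Mean hitting times on $\mathbb T$ are at most $d^2n^{d+1}$, so optional stopping gives the claim. ∎

### A.2. Proof of Corollary 1.3

Take $\sigma\equiv1$, so that $Z=p^N\xi$, and put $c(v)=\mathbb Q(F_v\equiv0)$. Let $\xi_j$ be the probability that no forbidden $v$ has $v(o)\le j$. Decomposing over the largest marked circulation with $v(o)\le2m$, as in Section 3.3,
$$1=\sum_{v:\,v(o)\le2m}p^{|\mathrm{supp}\,v|}\,c(v)\,\xi_{2m-v(o)}.$$

By Lemma 2.2, $\sum_{v(o)=j}c(v)=1/D$ for each $j$. So the circulations with full support contribute at most $(2m+1)p^N\xi_0/D\le(2m+1)\varepsilon$.

By Lemma 5.1, those with $\min v=0$ and $\max v>m$ have total weight at most $\sum_{k>m}(k+1)^{n^d}e^{-k^{1/3}}=o(1)$.

Section 5.4 also applies with $2m$ in place of $m$. Hence $\xi_j\sim\xi$ uniformly in $m\le j\le2m$, and
$$\frac1\xi\sim\sum_{\min v=0}p^{|\mathrm{supp}\,v|}c(v)=\sum_{A\ne\varnothing}\frac{(1-p)^{|A|}\,p^{N-|A|}}{D_{\mathbb T\setminus A}}+p^N\sum_{\min v=0}c(v).$$
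The last term is at most $n^dp^N/D=o(1/\xi)$. This gives the first formula.

On the cycle, $D=n2^{1-n}$. A set $A$ with gaps $g_1,\dots,g_k$ has $D_{\mathbb T\setminus A}=2^{k-n}\prod_ig_i$. Writing $[z^n]$ for the coefficient of $z^n$, we get
$$\mathbb EJ\sim2n^3\,[z^n]\Big(-\ln\Big(1+\frac{\ln(1-z)}{2\lambda}\Big)\Big).$$
The only singularity in the open unit disc is a logarithmic one at $z_*=1-e^{-2\lambda}$. The coefficient is therefore equivalent to $z_*^{-n}/n$. ∎
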